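\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}{Algorithm}
\renewcommand{\thealgorithm}{\Alph{algorithm}}

\DeclareMathOperator{\Bl}{Bl}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}

\begin{document}
\begin{abstract}
We show that a closed, connected 3-manifold is the real locus of a smooth, complete, rational real algebraic variety, provided that it is orientable or that its first mod~2 Betti number is at least two. This is false for projective varieties, and was previously known with Moishezon spaces in place of varieties. The proof simplifies a surgery presentation until each knot, taken by itself, is a fibre of a rational fibration. The corresponding flops are then schemes, and can be glued. One class of non-orientable manifolds with first mod~2 Betti number one is not covered.
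\end{abstract}
\title{The Nash conjecture for complete algebraic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main theorems}
Let $M$ be a closed, connected smooth manifold. Nash \cite{Nas52} conjectured that $M$ is diffeomorphic to the real locus $X(\RR)$ of a smooth rational variety $X$. If $X$ is required to be projective, this fails in dimension two by Comessatti \cite{Com14}, and in dimension three by Koll\'ar \cite{Kol98}. On the other hand, Koll\'ar \cite{Kol02} proved that every 3-manifold $M$ is the real locus of a smooth, compact Moishezon space birational to $\PP^3$. Our goal is to treat the class which lies between these two, namely complete varieties. Throughout, a variety is a separated \emph{scheme}.

The starting point is the work of Benedetti and Marin \cite{BM92}, on which Koll\'ar's proof is also based. The effect of an Atiyah flop on a real locus is a Dehn surgery with half-integral coefficient, called a \emph{topological flop}. Up to such surgeries, every closed, connected 3-manifold is either an iterated blow-up of $S^3$, or the torus bundle $T_\ast$ over the circle with monodromy
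$\left(\begin{smallmatrix}0&1\\1&1\end{smallmatrix}\right)$.

Koll\'ar approximates each surgery knot by a general rational curve, blows up curves without real points until the normal bundle is $\OO(-1)^2$, and flops. The last step is analytic, and there is no reason for the result to be a scheme. We use instead that the flop of a curve in a fibre of a morphism to a surface can be made projective over that surface. Being a scheme is a local property. As in Hironaka's example \cite[App.~B, 3.4.1]{Har77}, we may therefore work separately in different open sets, and use a different fibration for each knot. The knots must be very simple, but they may be linked in an arbitrary way.

We carry this out on a class of blow-ups of the quadric threefold, which we call \emph{models} (see Definition~\ref{def-model}).

\begin{theorem}[Realisation of flops by schemes]
\label{thm-flops}
Let $X_0$ be a model, and let $M$ be obtained from $X_0(\RR)$ by topological flops. Then there is a smooth, complete real variety $X$, birational to $X_0$, such that $X(\RR)$ is diffeomorphic to $M$.
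\end{theorem}

The non-orientable case presents a particular difficulty. Here curves have to be blown up, and a surgery knot may cross their exceptional surfaces many times. Each crossing lowers the degree of the normal bundle, and a fibre can afford only two of them. We therefore arrange that all but two of the blown-up curves lie over points, where they can be absorbed into the fibration. We also give an algorithm which reduces the number of crossings using orientation preserving knots only. The models obtained in this way are general enough to give our main result.

\begin{theorem}[The Nash conjecture for complete threefolds]
\label{thm-main}
Let $M$ be a closed, connected 3-manifold which cannot be obtained from $T_\ast$ by topological flops. Then $M$ is diffeomorphic to the real locus of a smooth, complete variety which is birational to $\PP^3$ over $\RR$. In particular, this holds if $M$ is orientable or if $\dim H_1(M,\FF_2)\geq 2$.
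\end{theorem}

We do not know whether the conclusion holds for the manifolds obtained from $T_\ast$. They are all non-orientable with $H_1(M,\FF_2)=\FF_2$. The same class requires a separate construction in \cite[\S6]{Kol02}.

\subsection*{Applications}
By a theorem of Viterbo (see \cite{Kha02}), a hyperbolic 3-manifold is never the real locus of a smooth, projective rational threefold. We see that this, as well as the restrictions found in \cite{Kol98}, depends on projectivity and not just on algebraicity.

\begin{corollary}[Hyperbolic real loci]
Every closed, connected, orientable hyperbolic 3-manifold is the real locus of a smooth, complete rational variety.
\end{corollary}

The excluded class disappears after a single point has been blown up.

\begin{corollary}[One blow-up suffices]
For every closed, connected 3-manifold $M$, the manifold $M\#\RP^3$ is the real locus of a smooth, complete rational variety.
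\end{corollary}

\subsection*{Outline of the paper}
Section~\ref{sec-prel} fixes the terminology and introduces the models. In Section~\ref{sec-moves}, we describe some moves on surgery presentations. They are used in Section~\ref{sec-alg} to make all knots simple. Section~\ref{sec-glue} explains how flops are constructed and glued as schemes. In Section~\ref{sec-real}, we realise simple knots as fibres and prove the theorems. Appendix~\ref{app-class} shows that there are enough models, and Appendix~\ref{app-dense} contains an approximation lemma for birational diffeomorphisms.

\section{Topological flops and models}
\label{sec-prel}
\subsection{Basic terminology}
Varieties and maps between them are defined over $\RR$. A point of a variety means a complex point. Homology has coefficients in $\FF_2$, and $b_1$ denotes the corresponding Betti number. We write $Q\subset\PP^4$ for the quadric $x_1^2+\cdots+x_4^2=x_0^2$, so that $Q(\RR)=S^3$.

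Let $J$ be an orientation preserving knot in a 3-manifold, with meridian $\mu$ and some longitude $\lambda$. A \emph{half-slope} on $J$ is a slope $2\lambda+p\mu$ with $p$ odd. Equivalently, it is the boundary of a M\"obius band with centre $J$. A full twist of the band changes $p$ by~2. Surgery along a half-slope is a \emph{topological flop}. For example, cutting along an orientable, two-sided surface and regluing by the square of a Dehn twist is a topological flop.

Manifolds related by topological flops are called \emph{equivalent}. Flops preserve orientability and mod~2 homology, including the map from the homology of the boundary \cite[Lemma~2.4]{Kol02}. A \emph{half-link} is a link with a half-slope on each component. By general position, a sequence of flops amounts to surgery on a single half-link. For the same reason, if $M$ and $M'$ are equivalent, then any blow-up of $M$ in a point or a knot is equivalent to such a blow-up of $M'$. Two half-links are \emph{equivalent} if their surgeries are diffeomorphic.

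\subsection{Models}
\begin{definition}
\label{def-model}
A \emph{model} is a variety $X_0$ obtained from $Q$ by blowing up, in this order:
\begin{enumerate}
\item distinct real points $p_1,\ldots,p_b$;
\item a real line $\Lambda_i$ in the exceptional plane over $p_i$, for $1\leq i\leq r$, where $r\leq b$;
\item at most two smooth curves, one after the other, whose real loci are knots transverse to the earlier exceptional surfaces.
\end{enumerate}
If $r>0$, we require at least one curve in (3).
\end{definition}

The next proposition is proved in Appendix~\ref{app-class}.

\begin{prop}
\label{prop-models}
Every closed, connected 3-manifold which is not equivalent to $T_\ast$ is equivalent to the real locus of a model.
\end{prop}

\subsection{Passes and beads}
Fix a model $X_0$, put $M_0=X_0(\RR)$, and let $P\subset M_0$ be the union of the exceptional surfaces. The complement of $P$ is the complement of a graph in $S^3$, so it is connected.

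In each exceptional surface we single out an open subset, called its \emph{face}. In cases (1) and (2), this is the part lying on no other exceptional surface. In case (3), we take the annulus over a fixed arc of the centre which avoids the earlier exceptional surfaces, and remove its intersection with the later one, if any. The faces of types (2) and (3) are connected and one-sided. Indeed, each is a punctured annulus whose core is a real line on which the exceptional divisor has degree $-1$. If there are faces of type (3), we fix one of them and call it $A$.

We only consider links which meet $P$ transversally, in general points of the faces. Any link can be put in this position by sliding its intersection points along the exceptional surfaces, starting with the youngest surface. The intersection points are called \emph{passes}. The passes through faces of types (2) and (3) are called \emph{beads}. The Jacobian of $M_0\to S^3$ vanishes to order 2, 3 and 1 along the three types of faces. Hence a loop is orientation preserving if and only if it has an even number of beads.

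\section{Moves on half-links}
\label{sec-moves}
Each move in this section changes one component $J$ of a half-link and adds some auxiliary components. The result is an equivalent half-link. We do not need to keep track of the slopes.

\begin{lemma}
\label{lem-insert}
Let $\Sigma$ be a compact planar surface, and let $\Sigma\times[0,1]$ be embedded so that it meets the link only in an arc of $J$ which is the graph of a path $\gamma$ in $\Sigma$. Let $\delta$ be a simple loop based at $\gamma(0)$. Then we may replace $\gamma$ by $\delta^{2}\gamma$, at the cost of adding two parallel copies of $\delta$ lying in a level $\Sigma\times\{s\}$.
\end{lemma}
\begin{proof}
Make the new arc vertical near the level $s$, close to $0$. Let $c$ and $c'$ be the boundary curves of an annular neighbourhood of $\delta$ in this level. Flops on $c$ and $c'$ reglue the level by $(t_ct_{c'}^{-1})^{\pm2}$, where $t_c$ is the Dehn twist. This diffeomorphism is isotopic to the identity by an isotopy which pushes the base point twice around $\delta^{\pm1}$. With the right sign, the surgery therefore returns $\Sigma\times[0,1]$, relative to its boundary, and turns the new arc into the old one. We transport the half-slope of $J$ along this identification.
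\end{proof}

\begin{lemma}[Reversal]
\label{lem-reverse}
Suppose that a subarc of $J$ is closed up, by an arc otherwise disjoint from the link, to an orientation preserving loop $a$. Then we may let $J$ run through $a$ in the opposite direction, at the cost of adding two copies of $a$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem-insert} to an annulus with core $a$, with $\delta=a^{-1}$.
\end{proof}

If $\Sigma$ is a pair of pants, we can choose generators $a,b$ of its fundamental group such that $a$, $b$ and $a^{-1}b$ are simple loops parallel to the boundary circles. We have
\begin{equation}
\label{eq-comm}
aba^{-1}b^{-1}=a^2(a^{-1}b)^2b^{-2}.
\end{equation}
So Lemma~\ref{lem-insert} allows us to insert or delete this commutator, at the cost of adding boundary parallel curves.

\begin{lemma}[Change of band]
\label{lem-band}
Suppose that $J$ is the band sum of disjoint knots $J_0$ and $K$ along a band $\alpha$, with $K$ orientation preserving. Let $\alpha'$ be an arc, otherwise disjoint from the link and the band, which starts on $J_0$ and ends on $K$ next to $\alpha$. Let $\gamma\subset J_0$ be an arc from the foot of $\alpha'$ to the foot of $\alpha$, and assume that the loop $a=\gamma\alpha\alpha'^{-1}$ is orientation preserving.

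Then we may replace $J$ by a band sum of $J_0$ and $K$ along $\alpha'$. The auxiliary components lie near $a\cup K$, and each runs at most once along $a$ and at most once along $K$.
\end{lemma}
\begin{proof}
A regular neighbourhood of $a\cup K$ containing the band is an orientable handlebody of genus two. Write it as $\Sigma\times[0,1]$, where $\Sigma$ is a pair of pants with generators $a$ and $b=\alpha'K\alpha'^{-1}$ as above. By twisting the parametrisations of the handles, we make $\alpha$ a vertical strip. The part of $J$ in the handlebody is then the graph of the path
$\gamma\alpha K\alpha^{-1}=aba^{-1}\gamma$.
By \eqref{eq-comm}, we may replace this path by $b\gamma$.
\end{proof}

A \emph{$\Delta$-move} is the local move on three strands in a ball which makes one strand travel around the other two along a commutator. Every knot in $S^3$ can be unknotted by $\Delta$-moves \cite{Mat87,MN89}. By \eqref{eq-comm}, we may perform a $\Delta$-move on $J$ at the cost of adding planar, and hence unknotted, curves in the ball.

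Our last move comes from the following relation. It is closely related to the description of the level four braid group in \cite{BM18}.

\begin{lemma}
\label{lem-four}
Let $\Sigma$ be a disc with four holes. The square of the Dehn twist about the outer boundary lies in the subgroup $G$ generated by squares of twists about curves surrounding at most three holes.
\end{lemma}
\begin{proof}
Put the holes in convex position. The mapping class group of $\Sigma$ relative to the boundary is generated by the central twists $t_i$ about single holes and the twists $t_{ij}$ about convex curves surrounding two holes. The subgroup $G$ is normal and contains the squares of these generators. It is enough to show that the quotient by $G$ is abelian.

The lantern relation says that $t_{ij}t_{ik}t_{jk}=z$, for a suitable order of the factors, where $z=t_{ijk}t_it_jt_k$ commutes with each factor. In the quotient, $t_{ij}t_{ik}=zt_{jk}$ therefore has square one, so $t_{ij}$ and $t_{ik}$ commute. Twists about disjoint curves commute as well. This leaves the pair $t_{13},t_{24}$. But $t_{24}$ is conjugate, by $t_{23}^{\pm1}$, to the twist about a curve disjoint from the curve of $t_{13}$. In the quotient this conjugation does not change $t_{24}$.
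\end{proof}

\section{The simplification algorithms}
\label{sec-alg}
Put $Y_0=Q$. For $1\leq j\leq b$, put $Y_j=\PP^3$, regarded as the target of the projection $\Bl_{p_j}Q\to\PP^3$ from $p_j$. This projection is an isomorphism near the real points. We have birational morphisms $X_0\to Y_j$ for all $j$.

\begin{definition}
\label{def-simple}
A knot $J\subset M_0$ is \emph{adapted} to $Y_j$ if the following conditions hold.
\begin{enumerate}
\item For each $i\neq j$, it has at most one pass over $p_i$. If it has one, we say that $p_i$ is \emph{marked}.
\item All but at most two of its beads lie over marked points.
\end{enumerate}
The image of $J$ in $Y_j(\RR)$ is then a smooth knot. An adapted knot with a half-slope is \emph{simple} if, in addition, the following conditions hold.
\begin{enumerate}
\setcounter{enumi}{2}
\item The image is isotopic to a round circle, or to a line in $\RP^3$.
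\item In the case of a circle without beads and marked points, the slope is $2\lambda\pm\mu$, where $\lambda$ is the zero framing.
\end{enumerate}
\end{definition}

The index $j$ is allowed to vary from one component of a link to another. We write $t(J)$ for the number of passes of $J$ through the face $A$, and $n(J)$ for the number of all other passes.

\begin{algorithm}[Reduction of passes]
\label{alg-reduce}
The input is a half-link in $M_0$. The output is an equivalent half-link all of whose components are adapted.
\begin{itemize}
\item[\bf A1.][Choose a component.] Choose a component $J$ such that either
(a)~$n(J)\geq4$, or
(b)~$J$ has two beads on the same face other than $A$, or
(c)~$J$ has two beads on $A$ and at least four beads in all.
If there is none, stop. In case (a) go to A2, and otherwise go to A4.

\item[\bf A2.][Split.] Cut $J$ into four arcs, each with a pass outside $A$. Join the cut points to a common point by arcs meeting $P$ only in $A$, so that the four resulting loops $K_1,\ldots,K_4$ are orientation preserving. Thicken this graph to $\Sigma\times[0,1]$, where $\Sigma$ is a disc with holes $K_1,\ldots,K_4$. Choose the framing along $J$ so that the surgery on $J$ is the square of a Dehn twist. Using Lemma~\ref{lem-four}, replace $J$ by curves surrounding at most three holes. Each of these is a copy of some $K_i$, with copies of at most two other holes attached to it by bands.

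\item[\bf A3.][Shorten the bands.] Suppose that one of these bands, ending on the hole $K$, has a pass outside $A$. Let $\alpha$ be its final part, starting just before the last such pass. Use Lemma~\ref{lem-band} to replace $\alpha$ by a band with the same ends which meets $P$ only in $A$. Repeat as long as possible, and return to A1.

\item[\bf A4.][Correct the parity.] Consider the two beads given by (b) or (c). If an arc of $J$ between them contains an odd number of beads, extend it past the first bead, close it up in $M_0\setminus P$, and apply Lemma~\ref{lem-reverse}. The two beads then become consecutive.

\item[\bf A5.][Cancel.] Since the face is connected and one-sided, it contains an arc joining the two beads along which the two strands of $J$ are oppositely directed. This exhibits $J$ as a band sum of orientation preserving knots $J_0$ and $K$, along a band $\alpha$ which crosses the face once. Apply Lemma~\ref{lem-band} as follows. In case (b), let $\gamma$ be short, and let $\alpha'$ meet $P$ in a single point of $A$. In case (c), name the knots so that $J_0$ has a bead, let $\gamma$ contain exactly one bead, and let $\alpha'$ avoid $P$. Return to A1.
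\end{itemize}
\end{algorithm}

\begin{proof}[Proof of correctness of Algorithm~\ref{alg-reduce}]
The required arcs exist because $M_0\setminus P$ is connected, and because a pass through $A$ can be used to correct the parity of a loop. If there is no face $A$, there are no beads either.

We show that each iteration replaces $J$ by finitely many knots for which the pair $(n,t)$ is lexicographically smaller. In Step~A2 we have $n(K_i)\geq1$ and $\sum n(K_i)=n(J)$. The auxiliary curves of Step~A3 have $n\leq 1+n(K)<n(J)$. When that step is finished, each band sum has $n<n(J)$, since it omits one of the holes.

Step~A4 does not change $n(J)$ or $t(J)$. The passes of its auxiliary curves are among those of $J$, and omit one of the two beads.

In Step~A5, the new band sum has lost both beads. An auxiliary curve runs at most once along each of $\gamma$, $\alpha$, $\alpha'$ and $K$, so it has lost at least one of them. In case (b), the only new passes lie on $A$, and $n$ drops. In case (c) there are no new passes, so $t$ drops and $n$ does not increase. Hence the algorithm terminates.

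Let $J$ be a component of the output. Since $n(J)\leq3$, there is at most one point $p_j$ over which $J$ has more than one pass. Put $j=0$ if there is none. A bead which does not lie over a marked point lies on a face of type (3) or over $\Lambda_j$. If there are two beads on $A$, there are no others. Otherwise each of these at most three faces carries at most one bead. Suppose that all three do. By parity there is a fourth bead, and there is also a second pass over $p_j$. This gives $n(J)\geq4$, a contradiction. Thus $J$ is adapted to $Y_j$.
\end{proof}

\begin{algorithm}[Unknotting]
\label{alg-unknot}
The input is a half-link with adapted components. The output is an equivalent half-link with simple components. We treat one component $J$ at a time, working in the space $Y(\RR)$ to which it is adapted. Let $\Theta\subset Y(\RR)$ be the graph over which $X_0\to Y$ is not an isomorphism. All moves are made in thin neighbourhoods of graphs avoiding $\Theta$ and the other components.
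\begin{itemize}
\item[\bf B1.][Reduce the intersection with a plane.] If $Y=Q$, go to B2. Otherwise choose a surface $\Pi$, isotopic to a projective plane and transverse to $J$. Push the points of $J\cap\Pi$ along $J$, by an isotopy of $\Pi$, into an arc of $J$ disjoint from $\Theta$. Take two consecutive ones in this arc. As $\Pi$ is one-sided, they exhibit $J$ as a band sum as in A5, where $K$ contains the part of the arc between them. Apply Lemma~\ref{lem-band} with $\gamma$ short and $\alpha'$ disjoint from $\Pi$. Repeat until $J$ meets $\Pi$ at most once.

\item[\bf B2.][Unknot.] Use $\Delta$-moves to unknot $J$, and each auxiliary curve from B1, in the sphere $Q(\RR)$ or $\RP^3/\Pi$. In the second case, keep the moves away from the point $\Pi/\Pi$.

\item[\bf B3.][Adjust the slopes.] If one of the resulting knots is a circle without beads and marked points, add meridians with slopes $2\lambda\pm\mu$ until its own slope is $2\lambda\pm\mu$.
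\end{itemize}
\end{algorithm}

\begin{proof}[Proof of correctness of Algorithm~\ref{alg-unknot}]
Loops avoiding $\Theta$ have no beads, so they are orientation preserving and the moves are allowed. The beads and marked points of $J$ are unchanged, and the auxiliary curves have none. The auxiliary curves from Step~B1 meet $\Pi$ at most once, and those from Step~B2 are unknotted in a ball. A knot which meets $\Pi$ at most once and is unknotted in $\RP^3/\Pi$ is isotopic to a circle or a line. Finally, a meridian as in Step~B3 compensates for a change of the odd integer $p$ by $\pm4$, and is itself simple.
\end{proof}

\section{Flopping charts}
\label{sec-glue}
Let $C\cong\PP^1$ be a curve with normal bundle $\OO(-1)^2$ in a smooth real threefold. A real subbundle $\OO(-1)$ gives a M\"obius band along $C(\RR)$. On the real locus, the flop of $C$ is the topological flop along this band \cite[Prop.~3.8]{Kol02}.

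\begin{definition}
Let $J\subset M_0$ be a knot with a half-slope. A \emph{flopping chart} for $J$ consists of a birational morphism $\varphi\colon V\to X_0$ from a smooth variety, a curve $C\cong\PP^1$ in $V$, and a closed subset $B\subset X_0$ of dimension at most one without real points. We require the following.
\begin{enumerate}
\item The morphism $\varphi$ is an open immersion outside $\varphi^{-1}(B)$.
\item The normal bundle of $C$ is $\OO(-1)^2$, and the flop $V^+$ of $C$ is a variety.
\item The knot $C(\RR)$, with its M\"obius band, is mapped to $J$ with its half-slope.
\end{enumerate}
The \emph{support} of the chart is $B\cup\varphi(C)$.
\end{definition}

Note that $V$ may be replaced by any Zariski neighbourhood of $C$.

\begin{prop}
\label{prop-glue}
Suppose that the components of a half-link in $M_0$ have flopping charts with pairwise disjoint supports. Then the result of the surgery is the real locus of a smooth, complete variety birational to $X_0$.
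\end{prop}
\begin{proof}
Denote the charts by $(\varphi_i,V_i,C_i,B_i)$, and shrink each $V_i$ so that its image avoids the other supports. Put $X^\circ=X_0\setminus\bigcup B_i$. Glue each $V_i$ to $X^\circ$ along $\varphi_i^{-1}(X^\circ)$. This gives a smooth scheme $\widetilde X$ over $X_0$. The open sets $X_0\setminus\bigcup_{k\neq i}B_k$ cover $X_0$. Over the $i$-th one, $\widetilde X$ is the union of $X^\circ$ and $V_i$, and their intersection is all of $X^\circ\times_{X_0}V_i$. Hence $\widetilde X$ is separated. Since the sets $B_i$ have no real points, we have $\widetilde X(\RR)=M_0$.

Now replace each $V_i$ by $V_i^+$, and call the resulting smooth scheme $X^+$. The blow-up of $\widetilde X$ in the disjoint curves $C_i$ is separated and admits a proper, surjective morphism to $X^+$. Hence $X^+$ is separated too. Its real locus is the result of the surgery.

By the theorems of Nagata and Hironaka, $X^+$ is open in a smooth, complete variety $X$. As $X^+(\RR)$ is compact, its complement in the 3-manifold $X(\RR)$ is open. This complement lies in a subvariety of lower dimension, so it is empty.
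\end{proof}

All our charts come from the following construction.

\begin{lemma}
\label{lem-fibre}
Let $\pi\colon U\to S$ be a smooth, projective morphism to a smooth surface, and let $C\cong\PP^1$ be the fibre over a real point $s$. Let $D\subset U$ be a smooth, possibly disconnected, real curve meeting $C$ in exactly two points $a,b$. Assume that its tangents at these points map to distinct lines $L_a,L_b\subset T_sS$. After shrinking $S$ around $s$, the strict transform of $C$ in $V=\Bl_DU$ has normal bundle $\OO(-1)^2$, and its flop is projective over $S$.
\end{lemma}
\begin{proof}
The normal bundle of $C$ is $T_sS\otimes\OO$. The normal bundle of its strict transform is the subsheaf
\begin{equation}
\label{eq-normal}
\bigl(L_a\otimes\OO(-b)\bigr)\oplus\bigl(L_b\otimes\OO(-a)\bigr).
\end{equation}
Shrink $S$ so that every other fibre meets $D$ in a scheme of length at most one. Then $-K_V$ has degree zero on the strict transform of $C$, and positive degree on every other component of a fibre. By the relative base point free theorem \cite[Thm.~3.24]{KM98}, it defines a projective morphism which contracts exactly this curve. The flop exists and is projective over $S$ by \cite[Thm.~6.14]{KM98}. It is defined over $\RR$ by uniqueness.
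\end{proof}

The trivialisation of the normal bundle of $C$ gives a framing of $C(\RR)$. We describe the resulting half-slope in terms of this framing.

\begin{lemma}
\label{lem-slope}
In the situation of Lemma~\ref{lem-fibre}, the following holds.
\begin{enumerate}
\item If $b=\bar a$, the half-slope is $2\lambda\pm\mu$, where $\lambda$ is given by the framing. Replacing $L_a$ by its conjugate changes the sign.
\item If $a$ and $b$ are real, the M\"obius band is the transform of the constant line field $L_a$. If we keep $C(\RR)$ and $D(\RR)$ fixed and rotate the framing by a suitable angle function supported near $b$, this recipe gives any prescribed half-slope.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $l$ span $L_a$. In the first case, a real subbundle $\OO(-1)$ of \eqref{eq-normal} is spanned by $(t-\bar a)l+(t-a)\bar l$, where $t$ is a real coordinate on $C$. This vector makes half a turn as $t$ runs through $\RR$. The direction of the turn is reversed when $l$ is conjugated.

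In the second case, the first summand of \eqref{eq-normal} is real. Let $t$ vanish at $b$, and let $e_1,e_2$ be a local normal frame with $e_1\in L_b$. Then $e_1,te_2$ is a normal frame after the blow-up. The line field with angle $\theta(t)$ is transformed into the one spanned by $(t\cos\theta,\sin\theta)$. If $\theta$ goes from $\pi/2$ to $3\pi/2$ for $t\leq0$, and returns to $\pi/2$ for $t\geq0$, this vector makes a full turn. Repeating this, in either direction, we reach all half-slopes.
\end{proof}

\section{Simple knots as fibres}
\label{sec-real}
We first construct fibrations of blow-ups of $\PP^3$ which have a prescribed fibre. Let $\rho\colon\PP^3\dashrightarrow\PP^1$ be the projection from a real line, called the \emph{axis}. Let $Y''$ be obtained from $\PP^3$ by real modifications of the following kinds, performed in distinct planes of the pencil:
\begin{enumerate}
\item[(a)] blowing up a point outside the axis;
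\item[(b)] blowing up such a point, and then a line in the exceptional plane other than the trace of the plane of the pencil;
\item[(c)] blowing up a line other than the axis.
\end{enumerate}

\begin{lemma}
\label{lem-section}
Let $J''\subset Y''(\RR)$ be a smooth section of $\rho$ over $\RP^1$ which avoids the axis, and which crosses the last exceptional surface of each modification. Fix a framing of $J''$ and finitely many points on it. Let $Z''\subset Y''$ be a closed subset of dimension at most one not containing the axis. Then there is a birational map $\varphi\colon\PP^1\times\Af^2\dashrightarrow Y''$, defined along $C=\PP^1\times\{0\}$, with the following properties.
\begin{enumerate}
\item It is a local isomorphism along $C(\RR)$. The framed knot $\varphi(C(\RR))$ is arbitrarily close to $J''$ and contains the given points.
\item The non-real points of $C$ are mapped to non-real points outside $Z''$.
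\item The closure of the image of each contracted divisor avoids $Z''$ and has no real points. Some non-real plane $\{\tau\}\times\Af^2$ is contracted.
\end{enumerate}
\end{lemma}
\begin{proof}
The complement of the axis in $\PP^3$ is a bundle of affine planes over $\PP^1$. Take a local coordinate $t$ on $\PP^1$ and suitable affine coordinates $u,v$ on the fibres. The three modifications have charts $(t,u/t,v/t)$, $(t,u/t,v/t^2)$ and $(t,u,v/t)$. Hence $J''$ lies in an open subset $\mathcal A\subset Y''$ which is a torsor under a vector bundle $\EE$ of rank two on $\PP^1$. For non-real $\tau$, the directions $L\subset\EE_\tau$ correspond to the points of the axis.

Choose a sequence of pairs $(\tau_\nu,L_\nu)$, dense among all such pairs, where the $L_\nu$ are non-real and avoid $Z''$, and the points $\tau_\nu,\bar\tau_\nu$ are all distinct. Let $\EE_m\supset\EE$ be the bundle whose sections may have a simple pole at $\tau_\nu$ in the direction $L_\nu$, and at $\bar\tau_\nu$ in the direction $\bar L_\nu$, for $\nu\leq m$. A homomorphism $\EE\to\OO(k)$ which extends to $\EE_m$ must kill $L_1,\ldots,L_m$. For fixed $k$ and large $m$, it is therefore zero. So the degrees of both summands of $\EE_m$ tend to infinity.

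Fix $m_0$ with $H^1(\EE_{m_0})=0$. Then $\mathcal A$ has a real section with poles of the allowed kind. For each further pair $(\tau,L)$, the bundle $\EE_{m_0}$ has a rational section with a single simple pole at $\tau$ in the direction $L$, and locally it can be chosen to depend continuously on $(\tau,L)$. Thus the closure of $\bigcup_m H^0(\EE_m)$, in the space of smooth sections over $\RP^1$, contains all these sections. By Runge's theorem, the closure is the whole space. Taking real parts gives the same statement for real sections.

For large $m$, we can therefore approximate $J''$ by a real section $\sigma$ of $\mathcal A$ with allowed poles, and the framing by real sections $e_1,e_2$ of $\EE_m$. A small correction from a fixed finite dimensional space makes $\sigma$ pass through the given points. Put
$$
\varphi(t,y_1,y_2)=\sigma(t)+y_1e_1(t)+y_2e_2(t).
$$
This map is birational and satisfies (1).

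Now increase $m$ and take the triple $(\sigma,e_1,e_2)$ general. For each non-real $t$, evaluation at $t$ is a surjection from the space of real triples to the product of the three complex fibres. In particular, $\sigma$ really has a pole at each $\tau_\nu$ with $\nu\leq m$. The residues of $\sigma$, $e_1$ and $e_2$ all lie in $L_\nu$. Hence $\varphi$ is defined at $(\tau_\nu,0)$, and it contracts $\{\tau_\nu\}\times\Af^2$ to the point $L_\nu$ of the axis.

Apart from these planes and their conjugates, the contracted divisors are the planes over the non-real points $t$ where $e_1$ and $e_2$ are dependent. Let $z\in Z''\cap\mathcal A$ lie over a non-real point $t$. The condition $\sigma(t)=z$ has real codimension four. So has the condition that $z-\sigma(t)$, $e_1(t)$ and $e_2(t)$ span at most a line. Since $z$ depends on two real parameters, neither occurs for a general triple. Likewise, the condition $e_1(t),e_2(t)\in L$ has real codimension four. The pairs $(t,L)$, with $L$ real or in $Z''$, depend on three real parameters, so this does not occur for such $L$. The real points of a non-real plane of the pencil lie on the axis. This proves (2) and (3).
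\end{proof}

\begin{prop}
\label{prop-chart}
Let $J\subset M_0$ be a simple knot, and let $Z\subset X_0$ be a closed subset of dimension at most one which is disjoint from $J$. Then some arbitrarily small perturbation of $J$ has a flopping chart whose support avoids $Z$, and whose support has no real points outside the knot.
\end{prop}
\begin{proof}
Let $J$ be adapted to $Y$.

\emph{Step 1: the partial blow-up.} Call the beads which do not lie over marked points \emph{free}. If there is exactly one, declare one more bead to be free. There are now either no or two free beads. Let $Y'\to Y$ be the blow-up of the marked points and of the lines $\Lambda_i$ carrying a bead which is not free. The morphism $X_0\to Y'$ is an isomorphism outside a closed subset $Z_0\subset Y'$ of dimension at most one. The image $J'$ of $J$ meets $Z_0$ only at the free beads. Near these, $Z_0$ is a smooth curve which is not tangent to $J'$, and $X_0$ is its blow-up. The normal bundle of $J'$ is trivial, since the number of free beads is even. Let $Z'$ be the union of $Z_0$ and the image of $Z$.

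\emph{Step 2: straightening.} If the image of $J$ in $Y(\RR)$ is isotopic to a line, let $c_0$ be a line in $Y^\flat=\PP^3$. Otherwise, let $c_0$ be a great circle in $Y^\flat=Q$. If $Y^\flat\neq Y$, we map $Y^\flat$ to $Y$ by stereographic projection from a real point outside $c_0$. Composing with the birational diffeomorphisms of Lemma~\ref{lem-dense}, we get birational maps $\chi\colon Y^\flat\dashrightarrow Y$. Near $c_0$ they converge to an open embedding which takes $c_0$ to the image of $J$.

The indeterminacy locus $B_0$ of $\chi^{-1}$ has dimension at most one and no real points. The automorphism group of $Y$ acts transitively, and its real points near the identity are Zariski dense in the identity component. After composing $\chi$ with a general such automorphism, we may assume that $B_0$ avoids the marked points and the image of $Z'$. We then regard $B_0$ as a subset of $Y'$.

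The map $\chi$ is a local isomorphism over the marked points, so the centres of $Y'\to Y$ can be pulled back along it. We distinguish three cases.
\begin{enumerate}
\item[(i)] The curve $c_0$ is a line. Let $Y''$ be the blow-up of $\PP^3$ in the pulled back centres.
\item[(ii)] The curve $c_0$ is a circle and there is a marked point $p_i$. Project $Q$ to $\PP^3$ from $\chi^{-1}(p_i)$. Near the real points this is the blow-up of that point, and it turns our knot into a knot close to a line. Let $Y''$ be the blow-up of $\PP^3$ in the remaining centres. If $\Lambda_i$ is among them, it has become a line in $\PP^3$.
\item[(iii)] The curve $c_0$ is a circle and there are no marked points. Put $Y''=Q$.
\end{enumerate}
In each case we obtain a birational map $\psi\colon Y''\dashrightarrow Y'$. Its inverse is defined at all real points, so $\psi$ takes non-real points to non-real points. It is a local isomorphism along $J''=\psi^{-1}(J')$, and every divisor contracted by $\psi$ has its image in $B_0$. Let $Z''$ be the union of the indeterminacy locus of $\psi$ and the preimage of $Z'$. It has dimension at most one, because $Z'$ avoids $B_0$.

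\emph{Step 3: the fibration.} In cases (i) and (ii), the knot $J''$ is a section for the projection from a general real axis, provided that the approximation in Step~2 is close enough. If $\Lambda_i$ is blown up in case (ii), we take the axis general in a plane which contains that line and is transverse to the knot. Apply Lemma~\ref{lem-section}, with the free beads as the given points. We are free to choose the framing. The curve $C$ is a fibre of $\PP^1\times\Af^2\to\Af^2$.

In case (iii), fix two points of $J''$, namely the free beads if there are any. The conics through these two points are the fibres of a projection $Q\dashrightarrow\PP^2$. So we may choose a real one, say $c$, which is close to $c_0$ and meets $Z''$ in no other point. Choose conjugate non-real points $x,\bar x\in c$. Projection from the line through them gives a morphism $\Bl_{x,\bar x}Q\to\PP^2$. The strict transform $C$ of $c$ is a smooth fibre, and the two exceptional planes are sections. The circle $c(\RR)$ and a nearby real fibre are disjoint circles on a common sphere, so the induced framing is the zero framing.

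Now compose with $\psi$. In all cases we have a fibration $U\to S$ with fibre $C$ and a birational morphism $\varphi\colon U\to Y'$. Here we have shrunk $S$, which allows us to remove any closed subset of $U$ disjoint from $C$. Let $B$ be the closure of the union of the images of the contracted divisors. By construction, $B$ avoids $Z'$ and has no real points. By Zariski's main theorem and purity of the exceptional locus, $\varphi$ is an open immersion outside $\varphi^{-1}(B)$. The non-real points of $C$ go to non-real points outside $Z'$. The knot $\varphi(C(\RR))$ is close to $J'$ and passes through the free beads, so it lifts to a knot close to $J$.

\emph{Step 4: the last blow-up.} Assume first that there are no free beads. Then $\varphi$ lifts to $X_0$ after shrinking $S$. In each case, $\varphi$ contracts a non-real section of $U\to S$. Inside this section, take the line through its point on $C$ in a non-real direction, and let $D$ be the union of this line and its conjugate. Blowing up $D$ does not change $B$. By Lemma~\ref{lem-slope}, we get either of the slopes $2\lambda\pm\mu$. In cases (i) and (ii) the framing is arbitrary, so we get any half-slope. In case (iii) we get the one required by Definition~\ref{def-simple}(4).

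Assume next that there are two free beads. Put $D=\varphi^{-1}(Z_0)$. After shrinking $S$, we have $\Bl_DU=U\times_{Y'}X_0$. By Lemma~\ref{lem-slope}, rotating the framing near one bead makes the lines $L_a,L_b$ distinct and gives the prescribed half-slope. Both conditions are open. In cases (i) and (ii), we make this rotation before applying Lemma~\ref{lem-section}. In case (iii), we make it in Step~2, by preceding $\chi$ with an approximation of a twist about $c_0$, as provided by Lemma~\ref{lem-dense}.

In either situation, Lemma~\ref{lem-fibre} shows that $V=\Bl_DU\to X_0$ is a flopping chart with the required properties.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-flops} and~\ref{thm-main}]
Let $M$ be obtained by surgery on a half-link in $M_0$. By Algorithms~\ref{alg-reduce} and~\ref{alg-unknot}, we may assume that all components are simple. Apply Proposition~\ref{prop-chart} to them in turn, with $Z$ equal to the union of the supports already constructed. The real locus of $Z$ consists of small perturbations of the earlier components, so it is disjoint from the later ones. Proposition~\ref{prop-glue} now gives Theorem~\ref{thm-flops}.

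Theorem~\ref{thm-main} follows from this and Proposition~\ref{prop-models}, since $Q$ is rational over $\RR$. For its last assertion, note that $T_\ast$ is non-orientable with $b_1=1$, and that flops preserve both properties.
\end{proof}

\appendix
\section{Three-manifolds up to flops}
\label{app-class}
We deduce Proposition~\ref{prop-models} from the following theorem of Benedetti and Marin, in the form given in \cite[Thm.~2.6 and Prop.~3.9]{Kol02}.

\begin{theorem}[\cite{BM92}]
\label{thm-BM}
Every closed, connected 3-manifold is equivalent either to $T_\ast$ or to a manifold obtained from $S^3$ by repeatedly blowing up points and knots.
\end{theorem}

Benedetti and Marin in fact classify 3-manifolds up to equivalence, and we claim no novelty for the two lemmas below. We include direct proofs of the statements we need. The \emph{kernel} of a 3-manifold $W$ means the kernel of $H_1(\partial W)\to H_1(W)$. It is a Lagrangian subspace.

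\begin{lemma}
\label{lem-rel}
Let $W$ be a compact, connected, orientable 3-manifold with connected boundary. Let $H$ be any handlebody with the same boundary and the same kernel. Then $W$ is equivalent, relative to the boundary, to $H\#k\RP^3$ for some $k\geq0$.
\end{lemma}
\begin{proof}
Assume first that $W$ is a handlebody. The diffeomorphisms of $H$ induce all symplectic automorphisms of $H_1(\partial H)$ preserving the kernel. Hence $W$ is obtained by regluing $H$ by a mapping class which acts trivially on mod~2 homology. Such a class is a product of squares of Dehn twists \cite{Hum92}, and the claim follows.

In general, $W$ is the union of a handlebody $H'$ and a collar of $\partial W$ with $m$ one-handles attached. We use induction on $m$. By the first case, we may replace $H'$ by any handlebody with the same kernel. In particular, we can make any given non-separating curve in this kernel bound a disc. Let $\alpha$ be the belt circle of a one-handle. If $\alpha$ lies in the kernel of $H'$, we make it bound a disc and split off a summand $S^1\times S^2$, which is a flop of $\RP^3$. Otherwise the kernel contains a curve meeting $\alpha$ once. We make this curve bound a disc and cancel the handle. In both cases $m$ drops.
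\end{proof}

In particular, a closed, connected orientable 3-manifold is equivalent to a connected sum of copies of $\RP^3$. For a closed 3-manifold $M$, put $w=w_1(M)$, and let $R(M)$ be the radical of the form $(x,y)\mapsto wxy$ on $H^1(M)$.

\begin{lemma}
\label{lem-nonor}
Let $M$ be closed, connected and non-orientable.
\begin{enumerate}
\item If $w^2\neq0$, then $M$ is equivalent to a connected sum of copies of $\RP^2\times S^1$ and $\RP^3$.
\item If $w^2=0$ and $\dim R(M)\geq3$, then $M$ is equivalent to some $M'\#\RP^3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F$ be a connected surface dual to $w$. It is orientable, and after adding a tube we may assume that it is one-sided. Its exterior $W$ is orientable, and $p\colon\partial W\to F$ is a connected double cover. Let $e\in H_1(F)$ be dual to $w|_F$, and let $\iota\colon H_1(F)\to H_1(\partial W)$ be the transfer. Then $\iota$ is adjoint to $p_\ast$, the image of $p_\ast$ is $e^\perp$, and the kernel of $p_\ast$ is the image of $\iota$.

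Let $L$ be the kernel of $W$. By the Mayer--Vietoris sequence, the kernel of $H_1(F)\to H_1(M)$ is $K=p_\ast L$. We have $w^2=0$ if and only if $e\in K$. The restriction map $H^1(M)\to H^1(F)\cong H_1(F)$ has image $K^\perp$, so
\begin{equation}
\label{eq-rad}
\dim R(M)=b_1(M)-\dim K^\perp+\dim(K\cap K^\perp).
\end{equation}
Flops inside $W$ therefore preserve the hypotheses of (1) and (2).

Let $c$ be a simple curve whose class lies in $K\setminus\{0,e\}$, and let $v$ be a lift of $c$ to $\partial W$. Write $v=l+\iota(d)$ with $l\in L$. Let $\delta$ be a simple curve with $\delta\cdot c=\delta\cdot e=1$. The square of the twist about $\delta$ lifts to the twist about $p^{-1}(\delta)$. It fixes the class of $c$ and adds $\iota(\delta)$ to $v$. The classes of such $\delta$ span $(c+e)^\perp$. Since $\iota(K^\perp)\subset L$, we can arrange that $v\in L$ provided that
\begin{equation}
\label{eq-bit}
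e\notin K\qquad\text{or}\qquad(c+e)\cdot d=0.
\end{equation}
By Lemma~\ref{lem-rel}, the curve $v$ then bounds a disc after flops in $W$, and we can compress $F$ along $c$. The new surface is connected and one-sided, because $c\notin\{0,e\}$. We repeat this until no curve satisfies \eqref{eq-bit}.

In case (1), we then have $K=0$, and $L=\ker p_\ast$ for dimension reasons. By Lemma~\ref{lem-rel}, the class of $M$ depends only on the genus $g$ of $F$ and on $k=b_1(M)-2g$. The manifold $\#g(\RP^2\times S^1)\#k\RP^3$ contains such a surface with $K=0$, namely the connected sum of the tori $\RP^1\times S^1$. This proves (1).

In case (2), we have $e\in K\cap K^\perp$. Suppose that $e,c_1,c_2$ are independent in this space. Represent $c_1$ and $c_2$ by disjoint curves, and choose lifts $v_i=l_i+\iota(d_i)$ such that $v_1+v_2$ is the class of a lift of a band sum of the two curves. We have $0=v_1\cdot v_2=c_1\cdot d_2+c_2\cdot d_1$, and hence
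$$
(c_1+c_2+e)\cdot(d_1+d_2)=(c_1+e)\cdot d_1+(c_2+e)\cdot d_2.
$$
So one of the three curves satisfies \eqref{eq-bit}, which is a contradiction. Thus $\dim(K\cap K^\perp)\leq2$. By \eqref{eq-rad}, the map $H_1(F)\to H_1(M)$ is not surjective. Then neither is $H_1(\partial W)\to H_1(W)$, so $k\geq1$ in Lemma~\ref{lem-rel}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-models}]
Let $N$ denote any connected sum of copies of $\RP^3$ and $\RP^2\times S^1$. We show by induction on $b_1(M)$ that $M$ is equivalent to some $N$ blown up successively in at most two knots. Note that blowing up a point just adds a summand $\RP^3$. By Theorem~\ref{thm-BM}, we may assume that there is a sequence of blow-ups $M=M^k\to\cdots\to M^0=S^3$. If one of the last three manifolds $M^k,M^{k-1},M^{k-2}$ is orientable or has $w^2\neq0$, then it is equivalent to some $N$, and we are done. This includes the case $k\leq2$.

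Otherwise all three are non-orientable with $w^2=0$. In particular, $R(M^{k-2})$ contains the non-zero class $w$. Blowing up a knot $\Gamma$ adds the class $\tau$ of the exceptional surface to $H^1$, and replaces $w$ by $w+\tau$. For pulled back classes $x,y$ we have $\tau xy=0$ and $\tau^2x=x(\Gamma)$, and we have $\tau^3=w(\Gamma)$. If $w^2$ vanishes both before and after the blow-up, then $\Gamma$ is null-homologous, and the dimension of the radical grows by one. The same is true for the blow-up of a point. Hence $\dim R(M)\geq3$, and $M$ is equivalent to $M'\#\RP^3$ with $b_1(M')\geq2$. The induction hypothesis applies to $M'$.

The blow-up of $\RP^3$ in a line is $\RP^2\times S^1$. So $N$ is the real locus of a variety obtained by steps (1) and (2) of Definition~\ref{def-model}. If $N$ is non-orientable and no knot is blown up, we obtain one of the summands $\RP^2\times S^1$ by blowing up a knot in a summand $\RP^3$ instead. Finally, a knot in the real locus of a smooth, projective rational threefold can be approximated by the real locus of a smooth rational curve. This follows from \cite{BK99} and \cite[II.3.14]{Kol96}, as explained in the proof of \cite[Thm.~4.1]{Kol02}. It provides the curves for step (3).
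\end{proof}

\section{Birational diffeomorphisms}
\label{app-dense}
Let $Y$ be $Q$ or $\PP^3$. A \emph{birational diffeomorphism} of $Y$ is a birational self-map which, together with its inverse, is defined at all real points. Let $\xi$ be the vector field on $Y(\RR)$ generating the rotations in a 2-plane of $\RR^4$, and let $f$ be a smooth function invariant under these rotations. The flow of $f\xi$ consists of \emph{twists} about the curve fixed by the rotations.

Density theorems for such groups go back to Lukacki\u\i\ \cite{Luk77}. See \cite{KM09} for an account, and for the use of twisting maps. We include a short proof of the version needed here.

\begin{lemma}
\label{lem-dense}
The $C^\infty$-closure of the group of birational diffeomorphisms of $Y$ contains all twists. It acts transitively on each isotopy class of knots in $Y(\RR)$.
\end{lemma}
\begin{proof}
If $f$ is an invariant regular function on $Y(\RR)$, then rotation by the angle $2\arctan f$ is a birational diffeomorphism. By the Weierstrass theorem and averaging, such functions are dense among the invariant smooth functions. Hence the closure contains the twists by small angles, and so all twists. By the product formula for flows, it contains the flows of all time dependent vector fields with values in the closed linear span of the fields $f\xi$.

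We claim that this span contains all divergence free fields. Let $\omega$ be a distributional 1-form annihilating every $f\xi$. The span is invariant under $\mathrm{SO}(4)$, so by convolution we may assume that $\omega$ is smooth. Then $\omega$ has integral zero over every orbit of every $\xi$, and in particular over all small round circles. It is therefore closed, and hence exact. So it annihilates the divergence free fields, and the claim follows from the Hahn--Banach theorem.

A vector field along a knot extends to a divergence free field, namely the curl of a field with suitable first derivatives along the knot. Applying this to the velocity of an isotopy proves the lemma.
\end{proof}

\begin{thebibliography}{Com14}
\bibitem[BM92]{BM92} R.~Benedetti and A.~Marin, \emph{D\'echirures de vari\'et\'es de dimension trois et la conjecture de Nash de rationalit\'e en dimension trois}, Comment. Math. Helv. 67 (1992), 514--545.
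\bibitem[BK99]{BK99} J.~Bochnak and W.~Kucharz, \emph{The Weierstrass approximation theorem for maps between real algebraic varieties}, Math. Ann. 314 (1999), 601--612.
\bibitem[BM18]{BM18} T.~Brendle and D.~Margalit, \emph{The level four braid group}, J. Reine Angew. Math. 735 (2018), 249--264.
\bibitem[Com14]{Com14} A.~Comessatti, \emph{Sulla connessione delle superficie razionali reali}, Ann. Mat. Pura Appl. 23 (1914), 215--283.
\bibitem[Har77]{Har77} R.~Hartshorne, \emph{Algebraic geometry}, Springer, 1977.
\bibitem[Hum92]{Hum92} S.~Humphries, \emph{Normal closures of powers of Dehn twists in mapping class groups}, Glasgow Math. J. 34 (1992), 313--317.
\bibitem[Kha02]{Kha02} V.~Kharlamov, \emph{Vari\'et\'es de Fano r\'eelles (d'apr\`es C.~Viterbo)}, S\'eminaire Bourbaki, Ast\'erisque 276 (2002), 189--206.
\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
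\bibitem[Kol98]{Kol98} J.~Koll\'ar, \emph{The Nash conjecture for threefolds}, Electron. Res. Announc. Amer. Math. Soc. 4 (1998), 63--73.
\bibitem[Kol02]{Kol02} J.~Koll\'ar, \emph{The Nash conjecture for nonprojective threefolds}, Contemp. Math. 312 (2002), 137--152. Numbering as in arXiv:math/0009108.
\bibitem[KM09]{KM09} J.~Koll\'ar and F.~Mangolte, \emph{Cremona transformations and diffeomorphisms of surfaces}, Adv. Math. 222 (2009), 44--61.
\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem[Luk77]{Luk77} A.~M.~Lukacki\u\i, \emph{The structure of Lie algebras of spherical vector fields and the diffeomorphism groups of $S^n$ and $\RP^n$}, Sibirsk. Mat. Zh. 18 (1977), 161--173.
\bibitem[Mat87]{Mat87} S.~V.~Matveev, \emph{Generalized surgeries of three-dimensional manifolds and representations of homology spheres}, Mat. Zametki 42 (1987), 268--278.
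\bibitem[MN89]{MN89} H.~Murakami and Y.~Nakanishi, \emph{On a certain move generating link-homology}, Math. Ann. 284 (1989), 75--89.
\bibitem[Nas52]{Nas52} J.~Nash, \emph{Real algebraic manifolds}, Ann. of Math. 56 (1952), 405--421.
\end{thebibliography}
\end{document}
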